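\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathscr O}
\newcommand{\HH}{\mathcal H}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Pic}{Pic}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{corollary}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[prop]{Example}
\newtheorem{remark}[prop]{Remark}

\title{The interpolation problem for unobstructed space curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Interpolation, Hilbert scheme, normal bundle, Lagrangian subvariety.}
\subjclass[2020]{Primary 14H50; Secondary 14C05, 14H60.}

\begin{document}

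\begin{abstract}
We determine which generically reduced components of the Hilbert scheme of smooth curves of degree $d$ in $\PP^3$ contain a curve through $2d$ general points. The only obstruction comes from a surface of degree $s$, with $s^2<d$, containing the general curve. This solves the interpolation problem for every component whose general curve satisfies $H^1(N_C)=0$, with no assumption on genus or moduli.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
Let $\HH$ be an irreducible component of the Hilbert scheme of $\PP^3$ whose general point is a smooth connected curve $C$ of degree $d$. The \emph{interpolation problem} asks for the number
\[
m(\HH)=\max\{\,k \mid k\text{ general points of }\PP^3\text{ lie on a curve of }\HH\,\}.
\]
The dimension of $\HH$ is at least $\chi(N_C)=4d$, and passing through a point imposes two conditions. So one expects
\begin{equation}\label{eq:expected}
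m(\HH)\geq 2d,
\end{equation}
and then necessarily $m(\HH)=2d$ if $\dim \HH=4d$.

The problem was studied systematically by Perrin \cite{Perrin}, using liaison and the normal bundle. For the components of nondegenerate curves with general moduli it is solved. After work of Ellingsrud--Hirschowitz \cite{EH}, Perrin, Stevens \cite{Stevens} and Atanasov \cite{At}, Vogt \cite{Vogt} proved that \eqref{eq:expected} holds for these Brill--Noether components unless the degree and genus are $(5,2)$ or $(6,4)$. Atanasov--Larson--Yang \cite{ALY} and Larson--Vogt \cite{LV} treated nonspecial and Brill--Noether curves, respectively, in every $\PP^r$. Beyond the Brill--Noether range, particular components with good interpolation properties have been constructed, see for instance \cite{EH,Perrin,BEF}. These methods start from an explicit curve or degeneration in the component. For an arbitrary component none is available, and we know of no earlier criterion for \eqref{eq:expected} in that generality.

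\subsection{Main result}
Let $s$ be the least degree of a surface containing a general curve $C$ of $\HH$. If $d>s^2$, this surface is unique by B\'ezout's theorem. As $C$ varies, it then describes an irreducible family in $|\OO_{\PP^3}(s)|$, whose dimension we denote by $b(\HH)$. The surface passes through every point of the curve, so
\begin{equation}\label{eq:obvious}
m(\HH)\leq b(\HH)\qquad\text{if }d>s^2.
\end{equation}
This explains Vogt's two exceptions, where $s=2$ and $b(\HH)=9$. We prove that on a generically reduced component nothing else can go wrong.

\begin{theorem}\label{thm:main}
Assume that the Hilbert scheme is generically reduced along $\HH$. Then $m(\HH)<2d$ if and only if
\[
d>s^2\qquad\text{and}\qquad b(\HH)<2d.
\]
In that case, the surface of degree $s$ containing a general curve of $\HH$ is normal, and
\[
m(\HH)=b(\HH)\geq 2s^2+1.
\]
\end{theorem}

In particular $m(\HH)\geq\min\{2d,\,2s^2+1\}$ for every generically reduced component. For those of the expected dimension we get an exact formula.

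\begin{corollary}\label{cor:main}
Let $C\subset\PP^3$ be a smooth connected curve of degree $d$ with $H^1(N_C)=0$, and let $\HH$ be the component containing it. Then
\[
m(\HH)=
\begin{cases}
2d & \text{if }d\leq s^2,\\
\min\{2d,\,b(\HH)\} & \text{if }d>s^2.
\end{cases}
\]
If $C$ lies on no surface of degree less than $\sqrt d$, then the normal bundle of a general deformation of $C$ is semistable.
\end{corollary}

For Brill--Noether space curves, the finer question of stability of the normal bundle was settled in \cite{CLV}. In Section \ref{sec:examples} we show that the bounds in Theorem \ref{thm:main} are attained, and that infinitely many components with $H^1(N_C)=0$ violate \eqref{eq:expected}. Two cases remain outside our results: we say nothing about generically nonreduced components, and when $\dim\HH>4d$ and \eqref{eq:expected} holds, we do not determine by how much $m(\HH)$ exceeds $2d$.

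\medskip
\noindent
\emph{Conventions.}
We work over $\C$, and ``general'' refers to a dense Zariski open set. From now on $\HH$ is generically reduced. We shrink parameter spaces freely, so we may take $\HH$ to be smooth, with $T_C\HH=H^0(N_C)$. We write $R_k=H^0(\OO_{\PP^3}(k))$ and fix a generator $\Omega$ of $H^0(K_{\PP^3}(4))$. The smooth locus of a quartic $S=\{q=0\}$ carries the symplectic form $\sigma=\Res(\Omega/q)$.

\section{The interpolation theorem}\label{sec:strategy}
Theorem \ref{thm:main} is a consequence of two statements, both proved in Section \ref{sec:proofs}. The first says that a failure of \eqref{eq:expected} is always caused by some surface.

\begin{theorem}\label{thm:surface}
Suppose $m(\HH)<2d$. Then for some $t$ there is a rational map
\[
\HH\dashrightarrow|\OO_{\PP^3}(t)|,\qquad C\mapsto Y_C,
\]
with image of dimension $m(\HH)$, such that $Y_C$ is an integral surface containing $C$.
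\end{theorem}

This is elementary, and it gives no information on the degree or the singularities of $Y_C$. The difficulty is that a surface of very large degree may move in a small family, provided it is very singular. The second statement excludes this.

\begin{theorem}\label{thm:normal}
Let $C\mapsto Y_C$ be a rational map assigning to a general curve of $\HH$ an integral surface of degree $t$ containing it. Suppose that its image $B$ has dimension less than $2d$. Then the general surface $Y_C$ is normal, and $\dim B\geq 2t^2+1$.
\end{theorem}

To prove Theorem \ref{thm:normal} we cut everything with a general quartic $S$. The cycles $C\cap S$ form a Lagrangian family on $S$. This is \cite[Lemma 1]{IM}, the analogue for curves of an observation of Tyurin on vector bundles, see \cite{Be}. As in the integrable systems of Donagi--Markman \cite{DM}, the Lagrangian condition ties the motion of the curve $Y_C\cap S$ to an abelian subvariety of the Jacobian of its normalization. A monodromy argument then shows that $Y_C\cap S$ moves as freely as possible. If $Y_C$ had a double curve, the nodes of $Y_C\cap S$ would form an isotropic family too. We rule this out by specializing $S$ to four planes.

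\begin{proof}[Proof of Theorem \ref{thm:main}]
If $d>s^2$ and $b(\HH)<2d$, then $m(\HH)<2d$ by \eqref{eq:obvious}.

Conversely, suppose $m(\HH)<2d$. By Theorems \ref{thm:surface} and \ref{thm:normal}, a general curve $C$ lies on a normal surface $Y_C$ of degree $t$, these surfaces form a family of dimension $m(\HH)$, and
\[
2d>m(\HH)\geq 2t^2+1.
\]
Hence $d>t^2$. By B\'ezout's theorem, $Y_C$ is the only surface of degree at most $t$ containing $C$. So $t=s$ and $m(\HH)=b(\HH)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The Hilbert scheme is smooth of dimension $4d$ at $C$. So $m(\HH)\leq 2d$, and the formula follows from Theorem \ref{thm:main}. If $C$ lies on no surface of degree less than $\sqrt d$, then $d\leq s^2$ by semicontinuity, and $m(\HH)=2d$. By generic smoothness, for a general curve $C'$ of $\HH$ and a general divisor $x$ of degree $2d$ on it, the map $H^0(N_{C'})\to N_{C'}|_x$ is onto, hence bijective. Thus $N_{C'}(-x)$ has no sections and Euler characteristic zero. Its line subbundles have $\chi\leq 0$, so it is semistable.
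\end{proof}

\begin{remark}\label{rmk:b}
The number $b(\HH)$ can be read off from a general curve. Let $d>s^2$, and let $Y\supset C$ be the surface of degree $s$. Since $H^0(\OO_Y(s))\to H^0(\OO_C(s))$ is injective, the differential of $C\mapsto Y$ has the same kernel as $H^0(N_C)\to H^0(\OO_C(s))$. If $Y$ is smooth along $C$, this kernel is $H^0(K_C(4-s))$, and therefore
\[
b(\HH)=\dim\HH-h^1(\OO_C(s-4)).
\]
\end{remark}

\section{Proofs}\label{sec:proofs}

\subsection{The surface swept out by the curves}
Let $\mathcal C_k\to\HH$ be the $k$-th fibre power of the universal curve. It is smooth and irreducible, and it has an evaluation map $e_k\colon\mathcal C_k\to(\PP^3)^k$. At a point $(C;x_1,\dots,x_k)$ with the $x_i$ distinct, the kernel and cokernel of $de_k$ are those of
\begin{equation}\label{eq:ev}
H^0(N_C)\to\bigoplus_i N_C|_{x_i}.
\end{equation}
By generic smoothness, $m(\HH)$ is the largest $k$ such that \eqref{eq:ev} is onto at a general point. Moreover, at a general point the fibre of $e_k$ is smooth, with tangent space the kernel of \eqref{eq:ev}. This is the usual translation of the problem to the normal bundle, cf.~\cite{Perrin,Vogt}.

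\begin{proof}[Proof of Theorem \ref{thm:surface}]
Put $m=m(\HH)$ and take a general point $(C;x_0,\dots,x_m)$ of $\mathcal C_{m+1}$. Let $V_i\subset H^0(N_C)$ consist of the sections vanishing at all $x_j$ with $j\neq i$, and let $V_\ast$ consist of those vanishing at all $m+1$ points. Each $V_i$ has codimension $2m$, so $\dim V_i\geq 4d-2m\geq 2$. Its image in $N_C|_{x_i}$ is nonzero because $x_i$ is general, and it is not the whole fibre by the definition of $m$. Thus $V_\ast$ is nonzero, of codimension $2m+1$. The $m+1$ lines $V_i/V_\ast$ are independent, so
\begin{equation}\label{eq:codim}
\operatorname{codim}\,(V_0+\dots+V_m)=m.
\end{equation}

Let $F_i$ be the component through $C$ of the fibre of $e_m$ over $(x_j)_{j\neq i}$, and define $F_\ast$ similarly using $e_{m+1}$. The map from the universal curve over $F_i$ to $\PP^3$ has rank two at $(C,x_i)$ and at all nearby points. So the curves of $F_i$ sweep out an integral surface $Y_i$. The family $F_\ast$ has positive dimension and its curves belong to every $F_i$. Hence $Y_0=\dots=Y_m$.

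This shows that the rational map on $\mathcal C_m$ which records the swept surface does not change when one of the marked points is moved. It therefore descends to a rational map $C\mapsto Y_C$ on $\HH$. The latter is constant along each $F_i$, so by \eqref{eq:codim} its image has dimension at most $m$. The dimension is at least $m$, because $m$ general points lie on one of the surfaces $Y_C$.
\end{proof}

\subsection{Quartic sections}\label{sec:quartic}
For the rest of Section \ref{sec:proofs} we are in the situation of Theorem \ref{thm:normal}. We start with the Lagrangian property mentioned in Section \ref{sec:strategy}, in a form that also applies to singular curves.

\begin{lemma}\label{lem:lagr}
Let $S=\{q=0\}$ be a smooth quartic. Let $Z$ be a smooth projective curve, possibly disconnected, and let $\varphi\colon Z\to\PP^3$ be a finite map transverse to $S$, with normal sheaf $N_\varphi$. Then the image of
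\[
H^0(N_\varphi)\to\bigoplus_{z\in\varphi^{-1}(S)}N_\varphi|_z=\bigoplus_{z\in\varphi^{-1}(S)}T_{\varphi(z)}S
\]
is isotropic for the sum of the forms $\sigma$. If $\varphi$ is an embedding of degree $d$, this image has dimension $4d$.
\end{lemma}

\begin{proof}
For sections $u,u'$ of $N_\varphi$, contracting $\Omega/q$ with $u$ and $u'$ gives a well-defined meromorphic $1$-form on $Z$. Its poles are simple and lie in $\varphi^{-1}(S)$, with residues $\sigma(u(z),u'(z))$ up to a common sign. The residue theorem gives the first claim.

For an embedding, $\det N_\varphi=K_Z(4)$, so $N_\varphi(-4)\cong N_\varphi^\vee\otimes K_Z$. The image then has dimension $h^0(N_\varphi)-h^0(N_\varphi(-4))=\chi(N_\varphi)=4d$.
\end{proof}

Shrink $B$ so that it is smooth and its surfaces admit a simultaneous resolution. Let $C$ be general and $Y=Y_C=\{f=0\}$. Write $\nu\colon X\to Y$ for the resolution and $A=\nu^\ast\OO(1)$. Since $\dim\HH>\dim B$, the curve $C$ moves on $Y$, so it is not contained in the singular locus. Set
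\[
M_j=H^0(X,K_X+jA),\qquad T=T_YB\subset H^0(\OO_Y(t))=H^0(\omega_Y(4)).
\]
A tangent vector to $B$ gives a first order deformation of $X\to\PP^3$, hence a section of the normal sheaf of this map. Contracting $\Omega$ with it gives a section of $K_X+4A$. Therefore
\[
T\subset M_4\subset H^0(\omega_Y(4)).
\]
Note that $T\neq 0$, as the curves of $\HH$ sweep out $\PP^3$.

The Kawamata--Viehweg and Grauert--Riemenschneider theorems \cite[\S 4.3]{Laz} give $H^i(K_X+jA)=0$ for $i,j>0$ and $R^1\nu_\ast K_X=0$. We use two consequences.
\begin{itemize}
\item[(V1)] The sheaf $\nu_\ast K_X$ is $3$-regular, so $\nu_\ast K_X(4)$ is globally generated.
\item[(V2)] If $E\subset X$ is the preimage of a general plane, then $M_j\to H^0(K_E+(j-1)A)$ is onto for $j\geq 2$.
\end{itemize}

For a general quartic $S=\{q=0\}$, the curve $\Gamma=\Gamma_q=\nu^{-1}(S)$ is smooth and connected, and it is the normalization of $Y\cap S$. Let $H^1(\Gamma)_{\mathrm{van}}$ be the orthogonal complement of $H^1(X)$ in $H^1(\Gamma)$. The map $\alpha\mapsto\Res(\alpha/q)$ identifies $M_4/qM_0$ with the $(1,0)$-part of $H^1(\Gamma)_{\mathrm{van}}$. If $\alpha\in T$, then up to sign the corresponding $1$-form is the contraction of $\sigma$ with the normal velocity of the moving curve $Y\cap S$.

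\begin{lemma}\label{lem:irred}
Over any dense open set of quartics on which $\Gamma_q$ is smooth, the local system $H^1(\Gamma_q,\C)_{\mathrm{van}}$ is irreducible or zero.
\end{lemma}

\begin{proof}
Since $Y$ is singular, we use the following form of Lefschetz theory, due to Brylinski \cite[\S 5]{Br}, see also \cite[Ch.~IV]{KW}. The zeroth perverse cohomology of the Radon transform is an equivalence between the categories of perverse sheaves on a projective space and on its dual, both taken modulo constant sheaves.

Apply this to the intersection complex of $Y$, placed in $\PP^{34}$ by the fourth Veronese embedding. It is simple, so its transform has exactly one nonconstant simple constituent. Over a dense open set, the transform is the local system $IH^1(Y\cap S)=H^1(\Gamma_q)$, which therefore has at most one nontrivial irreducible constituent. By Deligne's theorems \cite[4.1.1, 4.2.6]{De}, this local system is semisimple and its invariants come from $H^1$ of the total space of the linear system. That space is a projective bundle over $X$, so the invariants are $H^1(X)$. Thus the vanishing part has no trivial constituent, and the lemma follows.
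\end{proof}

The next result is where the hypothesis $\dim B<2d$ enters.

\begin{prop}\label{prop:dom}
For general $Y$ in $B$ and general $q\in R_4$, we have $T+qM_0=M_4$.
\end{prop}

\begin{proof}
Take $(C,q)$ general and put $n=4d$. The $n$ points of $C\cap S$ are smooth points of $Y\cap S$, so we may regard them as points of $\Gamma$. The map
\[
\gamma\colon\HH\dashrightarrow|\OO_S(t)|,\qquad C'\mapsto Y_{C'}\cap S,
\]
has constant rank $w$ near $C$, and $w\leq\dim B<n/2$. The image of its differential at $C$ is identified, by means of $\sigma$, with the image $W=W_q$ of $T$ in $M_4/qM_0\subset H^0(K_\Gamma)$.

Let $F$ be a small connected analytic neighborhood of $C$ in the fibre of $\gamma$. By the constant rank theorem $F$ is a manifold, and $d\gamma$ has the same image $W$ at every point of $F$. For $C'\in F$ the points of $C'\cap S$ lie on the fixed curve $Y\cap S$, so they define a holomorphic map
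\[
r=(x_1,\dots,x_n)\colon F\to\Gamma^n.
\]
The space $T_{C'}F$ has codimension $w$ in $H^0(N_{C'})$. By the dimension statement in Lemma \ref{lem:lagr}, at every point of $F$ we have
\begin{equation}\label{eq:rank}
\operatorname{rank}dr\geq n-w\geq w+1.
\end{equation}
We claim that $W$ is equal to
\[
W^+=\Big\{\beta\in H^0(K_\Gamma)\ \Big|\ \sum_jx_j^\ast\beta=0\text{ on }F\Big\}.
\]

Let $\beta\in W$, $C'\in F$ and $u\in T_{C'}F$. Write $\beta=d\gamma(v)$ with $v\in H^0(N_{C'})$. The component of $v(x_j)\in T_{x_j}S$ normal to $Y\cap S$ is the normal velocity of this curve, while $u(x_j)$ is tangent to it. So
\[
\sum_j\beta(u(x_j))=\pm\sum_j\sigma(v(x_j),u(x_j))=0
\]
by Lemma \ref{lem:lagr}. This proves $W\subset W^+$.

Suppose $\dim W^+\geq w+1$. By \eqref{eq:rank}, some $w+1$ of the components of $r$ define a submersion $F\to\Gamma^{w+1}$ near $C$. General points of $\Gamma$ impose independent conditions on $W^+$. So for some $C'\in F$ the evaluation map $W^+\to\bigoplus_jT^\vee_{x_j}\Gamma$ has rank at least $w+1$. But its image annihilates the image of $dr$, so its rank is at most $w$ by \eqref{eq:rank}. This contradiction proves the claim.

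Now $F$ is open in an irreducible algebraic variety $\overline F$, a component of the fibre of $\gamma$. Intersection with $S$ gives a rational map $\overline F\dashrightarrow\Pic^n(\Gamma)$, and $W^+$ is the space of translation invariant $1$-forms which pull back to zero. These are the forms vanishing on the abelian subvariety generated by differences of points of the image. Hence the subspace
\[
W_q\oplus\overline{W_q}\subset H^1(\Gamma_q,\C)_{\mathrm{van}}
\]
is defined over $\Q$.

Finally, keep $C$ fixed and let $q$ vary in a dense open set. The subspaces $W_q\oplus\overline{W_q}$ vary continuously and are rational, so they form a local subsystem. It is nonzero because $T\neq0$. By Lemma \ref{lem:irred} it is the whole vanishing cohomology, that is, $W_q=M_4/qM_0$.
\end{proof}

\subsection{Singular curves and irregularity}
The following argument is the standard one for equigeneric families of curves, cf.~\cite[Ch.~3, \S B]{HM}.

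\begin{lemma}\label{lem:nodal}
For general $Y$ and $S$, the curve $Y\cap S$ has at worst nodes.
\end{lemma}

\begin{proof}
Let $p$ be a singular point of $Y\cap S$, with preimages $p_1,\dots,p_k\in\Gamma$. By generality, $\nu$ is finite over $p$, and the points $p,p_1,\dots,p_k$ move holomorphically as $Y$ moves in $B$. So each $\alpha\in T$ gives $p$ a velocity $v\in T_pS$, and the $1$-form attached to $\alpha$ takes the value $\pm\nu^\ast(\iota_v\sigma)$ at $p_i$.

The map $M_4\to\bigoplus_iT^\vee_{p_i}\Gamma$ is onto by (V1), and it kills $qM_0$. By Proposition \ref{prop:dom} its restriction to $T$ is onto. Hence
\[
T_pS\to\bigoplus_iT^\vee_{p_i}\Gamma,\qquad v\mapsto\nu^\ast(\iota_v\sigma),
\]
is onto. This forces $k\leq2$, with smooth branches and distinct tangent lines.
\end{proof}

Let $D$ be the one-dimensional part of the singular locus of $Y$, with its reduced structure. By Lemma \ref{lem:nodal} there is a finite set $\Sigma\subset Y$ outside of which $Y$ has only an ordinary double curve and $\nu$ is the normalization. In particular, $X^\circ=X\setminus\nu^{-1}(\Sigma)$ is immersed in $\PP^3$.

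\begin{lemma}\label{lem:regular}
We have $H^0(\Omega^1_X)=0$.
\end{lemma}

\begin{proof}
We may assume $t\geq2$. Let $\eta\in H^0(\Omega^1_X)$. The normal bundle of $X^\circ\to\PP^3$ is $N=K_X+4A$. Let $\xi\in H^1(X^\circ,N^{-1})$ be the coboundary of $\eta$ for the sequence
\begin{equation}\label{eq:conormal}
0\to N^{-1}\to\nu^\ast\Omega^1_{\PP^3}\to\Omega^1_{X^\circ}\to0.
\end{equation}
We first show that for general $q$,
\begin{equation}\label{eq:trace}
\operatorname{tr}_{\Gamma_q}(\alpha\beta\xi)=0\qquad\text{for all }\alpha,\beta\in M_4.
\end{equation}
Here $\alpha\beta\xi\in H^1(X^\circ,K_X+4A)$ is restricted to $H^1(\omega_{\Gamma_q})$, and $\operatorname{tr}$ is the trace map.

By Proposition \ref{prop:dom} we may take $\alpha\in T$. The immersion $\Gamma\to S$ has normal bundle $N|_\Gamma\cong K_\Gamma$. Let $e\in H^1(T_\Gamma\otimes N^{-1})$ be the class of its normal sequence. Its conormal sequence is a quotient of the restriction of \eqref{eq:conormal}, so $\xi|_\Gamma=\pm e\eta$. Deforming $Y$ in the direction $\alpha$ deforms $\Gamma$ with Kodaira--Spencer class $\pm e\alpha$. The subspaces $H^1(X)\subset H^1(\Gamma)$ form a subvariation of Hodge structure over $B$, so $e\alpha\eta\in H^1(\OO_\Gamma)$ comes from $H^1(\OO_X)$. It is therefore orthogonal to the vanishing class defined by $\beta$. This proves \eqref{eq:trace}.

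The curves $\Gamma_q\subset X^\circ$ form a flat proper family over the set of quartics which miss $\Sigma$ and do not contain $Y$. The trace commutes with base change, so \eqref{eq:trace} also holds when $q=\ell_1\ell_2\ell_3\ell_4$ is a product of general linear forms. Let $E\subset X^\circ$ be the curve $\ell_1=0$. Multiplication by $\ell_2\ell_3\ell_4$ gives the natural inclusion $\omega_E\to\omega_{\Gamma_q}$, which is compatible with traces. Applying \eqref{eq:trace} to $\ell_2\ell_3\alpha$ and $\ell_4\beta$, we find
\[
\operatorname{tr}_E(\alpha\beta\xi)=0\qquad\text{for all }\alpha\in M_2,\ \beta\in M_3.
\]
By (V2), the class $\xi|_E\in H^1(-K_E-3A)$ thus annihilates the image of
\[
H^0(K_E+A)\otimes H^0(K_E+2A)\to H^0(2K_E+3A).
\]
On a curve of genus $\pi$, multiplication of sections is onto for two line bundles of degrees at least $2\pi$ and $2\pi+1$ \cite[Thm.~6]{Mu}. This applies here because $t\geq 2$. So $\xi|_E=0$ by Serre duality, and the section $\eta|_E$ of $\Omega^1_X|_E$ lifts to $\nu^\ast\Omega^1_{\PP^3}|_E\subset\OO_E(-A)^{\oplus4}$. This bundle has no sections. As $E$ is general, $\eta=0$.
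\end{proof}

It follows that $M_4/qM_0=H^0(K_\Gamma)$. So Proposition \ref{prop:dom} says that for general $Y$ and $q$,
\begin{equation}\label{eq:onto}
T\to H^0(K_\Gamma)\quad\text{is onto.}
\end{equation}

\subsection{Normality}
We need a fact about plane curves. Let $\mathcal S_{t,\delta}$ be the Severi variety of irreducible plane curves of degree $t$ with $\delta$ nodes and no other singularities. We use the following classical results, for which see \cite{Ha} and \cite{HM}.
\begin{itemize}
\item[(S1)] The nodes of a curve in $\mathcal S_{t,\delta}$ impose independent conditions on forms of any degree $\geq t-3$. The variety $\mathcal S_{t,\delta}$ is smooth, and its tangent vectors are given by the forms of degree $t$ through the nodes.
\item[(S2)] Mark $\delta$ nodes on a union of $t$ general lines, so that the complement of the marked nodes is connected. Then the union is a limit of curves in $\mathcal S_{t,\delta}$ whose nodes tend to the marked ones.
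\item[(S3)] The variety $\mathcal S_{t,\delta}$ is irreducible (Harris \cite{Ha}).
\end{itemize}
Fix affine coordinates $x,y$, and let $\{\phi=0\}$ be a curve in $\mathcal S_{t,\delta}$ with no node at infinity. For polynomials $g,g'$ of degrees at most $t-2$ and $t-1$ vanishing at the nodes, put
\begin{equation}\label{eq:pairing}
\langle g,g'\rangle_\phi=\sum_{p\text{ node}}\frac{g_xg'_y-g_yg'_x}{\phi_{xx}\phi_{yy}-\phi_{xy}^2}(p).
\end{equation}

\begin{lemma}\label{lem:plane}
If $\delta\geq1$, the pairing \eqref{eq:pairing} does not vanish identically on any nonempty analytic open subset of $\mathcal S_{t,\delta}$.
\end{lemma}

\begin{proof}
Otherwise, by (S3), it vanishes wherever it is defined. Let $\phi=\lambda_1\cdots\lambda_t$ be a product of general linear polynomials, with nodes $p_{ij}$. Since $\delta\leq\binom{t-1}2$, we can mark $\delta$ nodes as in (S2). The nodes $p_{ij}$ impose independent conditions in degree $\geq t-2$, as the polynomials $\phi/\lambda_i\lambda_j$ show. So polynomials of degree $t-2$ or $t-1$ through the marked nodes deform together with these nodes. By continuity, the sum \eqref{eq:pairing} for $\phi$, taken over the marked nodes, vanishes for all $g,g'$ through the marked nodes.

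Consider the graph on $\{1,\dots,t\}$ whose edges are the unmarked nodes. It is connected and not complete. So there are distinct $a,b,c$ such that $p_{ab}$ and $p_{bc}$ are unmarked and $p_{ac}$ is marked. Take
\[
g=\phi/\lambda_a\lambda_b,\qquad g'=\phi/\lambda_c.
\]
Both vanish at all marked nodes. The differential $dg'$ is nonzero only at the nodes $p_{cj}$, and among these $dg$ is nonzero only at $p_{ac}$ and $p_{bc}$. So only $p_{ac}$ contributes to the sum. There $dg$ and $dg'$ are nonzero multiples of $d\lambda_c$ and $d\lambda_a$. The sum is therefore nonzero, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:normal}]
Suppose that $D$ is nonempty, of degree $\delta$. Then $t\geq3$. Choose general planes $P_i=\{\ell_i=0\}$ for $i=1,\dots,4$, and put $q_0=\ell_1\ell_2\ell_3\ell_4$. Each $Y\cap P_i$ is an irreducible nodal curve. Its set of nodes $\Delta_i=D\cap P_i$ has $\delta$ elements and misses the other three planes. Let $\Delta$ be the union of the $\Delta_i$.

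We will use the following extension property.
\begin{itemize}
\item[(E)] Let $2\leq k\leq4$. A form of degree $t-4+k$ on $P_1$ extends to a form on $\PP^3$ with prescribed values on any given $k-1$ of the sets $\Delta_2,\Delta_3,\Delta_4$.
\end{itemize}
Indeed, if these sets are $\Delta_2,\dots,\Delta_k$, one corrects an arbitrary extension successively by terms $\ell_1\cdots\ell_{i-1}h_i$. This is possible by (S1), because $\deg h_i\geq t-3$. Property (E) persists if the points of $\Delta_i$ are moved slightly within $P_i$. Together with (S1), it shows that $\Delta$ imposes independent conditions on $R_t$.

\medskip\noindent
\emph{Step 1: a skew form.}
Let $(f',q')\in R_t\times R_4$ be close to $(f,q_0)$, and let $S'=\{q'=0\}$. Near each $p\in\Delta$ the surface $S'$ is smooth. In an affine chart, $f'|_{S'}$ has a unique critical point near $p$, which is nondegenerate. Its critical value is a holomorphic function of $(f',q')$, whose derivative at $(f,q_0)$ in a direction $g\in R_t$ is $g(p)$. So the locus $\mathcal V$ where all these critical values vanish is, after shrinking, a connected manifold on which the projection $(f',q')\mapsto q'$ is a submersion.

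A point of $\mathcal V$ determines a set $\Delta'$ of nodes of the curve $\{f'=q'=0\}$, close to $\Delta$. The spaces
\[
I(f',q')=\{\,g\in R_t\mid g|_{\Delta'}=0\,\}
\]
form the relative tangent bundle of that projection. For $g\in I(f',q')$ and $p\in\Delta'$, define $v_g(p)\in T_pS'$ by
\[
\Hess_p(f'|_{S'})(v_g(p),\,\cdot\,)=-d_p(g|_{S'}).
\]
This is the velocity of the node $p$ when $f'$ moves in the direction $g$. Then
\[
\psi(g,g')=\sum_{p\in\Delta'}\sigma(v_g(p),v_{g'}(p))
\]
is a skew form on $I(f',q')$, depending holomorphically on the point of $\mathcal V$.

\medskip\noindent
\emph{Step 2: $\psi$ vanishes on $\mathcal V$.}
Let $\widehat B\subset R_t$ be the affine cone over $B$. As $Y$ is general, the double curves of the nearby surfaces in $B$ form a family with a simultaneous normalization. So there is a map
\[
\widehat B\times R_{t-4}\times R_4\to\mathcal V,\qquad(f',h,q')\mapsto(f'+q'h,\,q'),
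\]
defined near $(f,0,q_0)$. Take $(f',q')\in\widehat B\times R_4$ general and close to $(f,q_0)$. By Lemma \ref{lem:nodal}, the quotient of $I(f',q')$ by $\C f'+q'R_{t-4}$ injects into the space of holomorphic $1$-forms on the normalization of $\{f'=q'=0\}$. So \eqref{eq:onto} gives
\begin{equation}\label{eq:tangent}
I(f',q')=T_{f'}\widehat B+q'R_{t-4}.
\end{equation}
For $g\in q'R_{t-4}$ we have $v_g=0$. For $g\in T_{f'}\widehat B$, the vectors $v_g(p)$ are the velocities of the points where the moving double curve meets $S'$. Lemma \ref{lem:lagr}, applied to the normalization of the double curve, now shows that $\psi=0$ at $(f',q')$. The same holds at $(f'+q'h,q')$, since $\psi$ only depends on the restriction of the equation to $S'$.

By \eqref{eq:tangent}, our map is a submersion at $(f',0,q')$. So $\psi$ vanishes on a nonempty open subset of $\mathcal V$, hence on all of $\mathcal V$.

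\medskip\noindent
\emph{Step 3: restriction to a plane.}
Let $(f',q_0)\in\mathcal V$, with nodes $\Delta'_i\subset P_i$, and put $\phi=f'|_{P_1}$. By (S1) and (E) with $k=4$, the map $f'\mapsto\{\phi=0\}$ is a submersion to $\mathcal S_{t,\delta}$. So these plane curves fill an open subset of $\mathcal S_{t,\delta}$.

Let $g,g'$ be forms on $P_1$ of degrees $t-2$ and $t-1$ vanishing on $\Delta'_1$. By (E), extend $g$ to a form vanishing on $\Delta'_4$, and $g'$ to a form vanishing on $\Delta'_2\cup\Delta'_3$. Then
\[
G=\ell_2\ell_3g,\qquad G'=\ell_4g'
\]
lie in $I(f',q_0)$. The form $G$ is identically zero on $P_2$ and $P_3$, and $G'$ is identically zero on $P_4$. So only the points of $\Delta'_1$ contribute to $\psi(G,G')$. In affine coordinates on $P_1$, the form $\sigma$ is a nonzero constant multiple of $dx\wedge dy/\ell_2\ell_3\ell_4$. At a node we have
\[
v_G=-\ell_2\ell_3\,(\Hess\phi)^{-1}dg,\qquad v_{G'}=-\ell_4\,(\Hess\phi)^{-1}dg'.
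\]
Hence $\psi(G,G')$ is a nonzero constant multiple of $\langle g,g'\rangle_\phi$. By Step 2, the pairing \eqref{eq:pairing} vanishes on an open subset of $\mathcal S_{t,\delta}$. This contradicts Lemma \ref{lem:plane}.

\medskip
We conclude that $D$ is empty. So the hypersurface $Y$ has isolated singularities, and it is normal. The curve $\Gamma=Y\cap S$ is a smooth complete intersection of type $(t,4)$, of genus $2t^2+1$. By \eqref{eq:onto}, $\dim B\geq2t^2+1$.
\end{proof}

\section{Curves on surfaces of low degree}\label{sec:examples}
We first check that the condition $d\leq s^2$ cannot be relaxed to $d\leq s^2+1$, and that the value $2s^2+1$ occurs.

\begin{example}
Consider conics, together with the general curves linked to a line by surfaces of degrees $(2,3)$, to a conic by $(3,4)$, and to a twisted cubic by $(4,5)$. Their degrees and genera are
\[
(2,0),\qquad(5,2),\qquad(10,12),\qquad(17,35).
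\]
They are arithmetically Cohen--Macaulay, so they are smooth points of the Hilbert scheme and their small deformations have the same Hilbert function \cite{El}. Thus $s=1,2,3,4$ respectively, and $d=s^2+1$.

For $s\leq3$ we have $b(\HH)\leq\dim|\OO_{\PP^3}(s)|=2s^2+1$. For $s=4$ we have $b(\HH)\leq33=2s^2+1$, since by the Noether--Lefschetz theorem a very general quartic contains no curve of degree $17$. In all four cases Theorem \ref{thm:main} gives
\[
m(\HH)=2s^2+1=2d-1.
\]
In the last case, any $2d=34$ points do lie on a quartic. So $b(\HH)$ cannot be replaced by $\dim|\OO_{\PP^3}(s)|$ in the theorem.
\end{example}

Unlike in the Brill--Noether range, there are infinitely many exceptions to \eqref{eq:expected} with $H^1(N_C)=0$.

\begin{corollary}
For every even $d\geq18$ there is a component $\HH$ of curves of degree $d$ and genus $4d-33$, whose general curve satisfies $H^1(N_C)=0$, such that $m(\HH)=33$.
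\end{corollary}

\begin{proof}
Every even lattice of signature $(1,1)$ is the Picard lattice of a K3 surface \cite{Mo}. So let $Y$ be a K3 surface whose Picard group has a basis $H,L$ with
\[
H^2=4,\qquad H\cdot L=d-16,\qquad L^2=-4.
\]
All squares in this lattice are divisible by $4$, and no nonzero class has square zero because $(d-16)^2+16$ is not a perfect square. So $Y$ has no $(-2)$-curves and no elliptic pencils. After changing the sign of the basis if necessary, $H$ embeds $Y$ as a quartic and $|4H+L|$ contains a smooth connected curve $C$ \cite{SD}. It has degree $d$ and genus $g=4d-33$.

The class $L$ has negative square, so it is not effective. Since $H^1(\OO_Y(-4))=0$, this gives $H^0(\OO_C(L))=0$. The twisted normal sequence
\[
0\to\OO_C(L)\to N_C(-4)\to\OO_C\to0
\]
can split only if the class of $C$ is proportional to $H$ \cite{EGPS}, which is not the case. Hence $H^1(N_C)=H^0(N_C(-4))^\vee=0$, and $C$ lies on a unique component $\HH$, of dimension $4d$.

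The quartics carrying such a lattice form a family of dimension $18+15=33$, and $\dim|C|=g$. Since $33+g=4d$ and each curve lies on only one quartic, these curves are dense in $\HH$. So $s=4$ and $b(\HH)=33$, and Theorem \ref{thm:main} gives $m(\HH)=33$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{At} A.~Atanasov, \emph{Interpolation and vector bundles on curves}, arXiv:1404.4892.

\bibitem{ALY} A.~Atanasov, E.~Larson, D.~Yang, \emph{Interpolation for normal bundles of general curves}, Mem. Amer. Math. Soc. \textbf{257} (2019).

\bibitem{BEF} E.~Ballico, Ph.~Ellia, C.~Fontanari, \emph{Maximal rank of space curves in the range A}, arXiv:1705.10113.

\bibitem{Be} A.~Beauville, \emph{Vector bundles on Fano threefolds and K3 surfaces}, arXiv:1906.03594.

\bibitem{Br} J.-L.~Brylinski, \emph{Transformations canoniques, dualit\'e projective, th\'eorie de Lefschetz, transformations de Fourier et sommes trigonom\'etriques}, Ast\'erisque \textbf{140--141} (1986), 3--134.

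\bibitem{CLV} I.~Coskun, E.~Larson, I.~Vogt, \emph{Stability of normal bundles of space curves}, Algebra Number Theory \textbf{16} (2022), 919--953.

\bibitem{De} P.~Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES \textbf{40} (1971), 5--57.

\bibitem{DM} R.~Donagi, E.~Markman, \emph{Spectral covers, algebraically completely integrable, Hamiltonian systems, and moduli of bundles}, Lecture Notes in Math. \textbf{1620}, Springer, 1996, 1--119.

\bibitem{El} G.~Ellingsrud, \emph{Sur le sch\'ema de Hilbert des vari\'et\'es de codimension $2$ dans $\PP^e$ \`a c\^one de Cohen--Macaulay}, Ann. Sci. \'Ecole Norm. Sup. \textbf{8} (1975), 423--431.

\bibitem{EGPS} G.~Ellingsrud, L.~Gruson, C.~Peskine, S.~A.~Str\o mme, \emph{On the normal bundle of curves on smooth projective surfaces}, Invent. Math. \textbf{80} (1985), 181--184.

\bibitem{EH} G.~Ellingsrud, A.~Hirschowitz, \emph{Sur le fibr\'e normal des courbes gauches}, C. R. Acad. Sci. Paris S\'er. I \textbf{299} (1984), 245--248.

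\bibitem{Ha} J.~Harris, \emph{On the Severi problem}, Invent. Math. \textbf{84} (1986), 445--461.

\bibitem{HM} J.~Harris, I.~Morrison, \emph{Moduli of curves}, Grad. Texts in Math. \textbf{187}, Springer, 1998.

\bibitem{IM} A.~Iliev, L.~Manivel, \emph{Prime Fano threefolds and integrable systems}, Math. Ann. \textbf{339} (2007), 937--955; arXiv:math/0606211.

\bibitem{KW} R.~Kiehl, R.~Weissauer, \emph{Weil conjectures, perverse sheaves and $l$-adic Fourier transform}, Springer, 2001.

\bibitem{LV} E.~Larson, I.~Vogt, \emph{Interpolation for Brill--Noether curves}, Forum Math. Pi \textbf{11} (2023), e25.

\bibitem{Laz} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem{Mo} D.~R.~Morrison, \emph{On K3 surfaces with large Picard number}, Invent. Math. \textbf{75} (1984), 105--121.

\bibitem{Mu} D.~Mumford, \emph{Varieties defined by quadratic equations}, in: Questions on algebraic varieties (C.I.M.E., Varenna, 1969), Cremonese, 1970, 29--100.

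\bibitem{Perrin} D.~Perrin, \emph{Courbes passant par $m$ points g\'en\'eraux de $\PP^3$}, M\'em. Soc. Math. France \textbf{28--29} (1987).

\bibitem{SD} B.~Saint-Donat, \emph{Projective models of K-3 surfaces}, Amer. J. Math. \textbf{96} (1974), 602--639.

\bibitem{Stevens} J.~Stevens, \emph{On the number of points determining a canonical curve}, Indag. Math. \textbf{51} (1989), 485--494.

\bibitem{Vogt} I.~Vogt, \emph{Interpolation for Brill--Noether space curves}, Manuscripta Math. \textbf{156} (2018), 137--147.

\end{thebibliography}

\end{document}
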